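\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\lc}{\lesssim}
\newcommand{\gc}{\gtrsim}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\inn}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp bounds for circular partial sums]
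{Sharp logarithmic bounds for circular partial sums and regularized disc multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{42B08, 42B15, 42B25}
\keywords{Disc multiplier, circular partial sums, polygon multiplier, Bochner--Riesz means, Besicovitch sets}

\begin{abstract}
We determine the growth of the $L^p$ norms of the circular partial sum operators for double Fourier series, uniformly in $4/3\le p\le 4$. For fixed $4/3<p<4$ the norm at radius $R$ is comparable to $(\log R)^{|1/p-1/2|}$. We prove the corresponding sharp bounds for mollified disc multipliers, Bochner--Riesz multipliers of small order, and regular polygons.
\end{abstract}

\maketitle

\section{Introduction}
For a function $f$ on $\T^2=(\R/2\pi\Z)^2$ let
\[
S_Rf(x)=\sum_{k\in\Z^2,\ |k|\le R}\widehat f(k)\,e^{i\inn kx}.
\]
Let $M_p$ be the space of Fourier multipliers of $L^p(\R^2)$ and let $\D$ be the unit disc. Fefferman \cite{Fe71} proved that $\one_\D\notin M_p$ for $p\ne2$, so the norms of $S_R$ on $L^p(\T^2)$ are unbounded in $R$. For $4/3\le p\le4$ they grow at most like a power of $\log R$, and the problem is to find this power. By duality it suffices to consider $2\le p\le4$.

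The problem has three familiar Euclidean forms. They concern the mollified disc multipliers
\[
h_\delta(\xi)=\big(\one_{[-1,1]}*\delta^{-1}\vartheta(\delta^{-1}\cdot)\big)(|\xi|),
\]
where $\vartheta\in C_c^\infty(-\frac12,\frac12)$ is fixed and has integral one, the Bochner--Riesz multipliers $m_\alpha(\xi)=(1-|\xi|^2)_+^\alpha$ as $\alpha\to0$, and the characteristic function of a regular $N$-gon $P_N$ inscribed in the unit circle.

Upper bounds go back to C\'ordoba \cite{Co77,Co79}. He showed that a bump function adapted to one annulus of width $\delta$ has $M_p$ norm $O((\log\frac1\delta)^{1/2-1/p})$. Beltran, Carbery, Roncal and Seeger \cite{BCRS} gave a proof that this is sharp, by running Fefferman's argument at a finite scale with the Besicovitch sets of Keich \cite{Ke}. They used it to disprove a variation norm estimate for circular means. For related necessary conditions see \cite{dlS,FdlS}. The multiplier $h_\delta$ is a sum of about $\log\frac1\delta$ such bump functions, and the difficulty lies in their interaction. Carbery and Seeger \cite{CS} recently proved that $\|h_\delta\|_{M_4}\approx\log\frac1\delta$, using radial functions for the lower bound. For $2<p<4$ their results read
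\begin{equation}\label{eq:known}
(\log\tfrac1\delta)^{\frac12-\frac1p}\lc\|h_\delta\|_{M_p}\lc(\log\tfrac1\delta)^{4(\frac12-\frac1p)},
\qquad \|m_\alpha\|_{M_p}\lc\alpha^{-4(\frac12-\frac1p)}.
\end{equation}
For polygons the bound of \cite{Co77} was improved by Accomazzo, Di Plinio, Hagelstein, Parissis and Roncal \cite{ADHPR}. To our knowledge the correct exponent was not known for any $p\in(2,4)$ in any of the four problems.

We show that it is $\frac12-\frac1p$, and we also describe the transition to the exponent $1$ at $p=4$. For $L\ge1$ and $2\le p\le4$ set
\[
\La_p(L)=L^{\frac12-\frac1p}\,\min\Big\{L,\frac1{4-p}\Big\}^{3/4}.
\]

\begin{thm}\label{thm:main}
Let $2\le p\le4$. Then, with constants independent of $p$,
\begin{enumerate}
\item[(i)] $\|S_R\|_{L^p(\T^2)\to L^p(\T^2)}\approx\La_p(\log R)$ for $R\ge3$,
\item[(ii)] $\|h_\delta\|_{M_p}\approx\La_p(\log\frac1\delta)$ for $0<\delta\le\frac13$,
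\item[(iii)] $\|m_\alpha\|_{M_p}\approx\La_p(\frac1\alpha)$ for $0<\alpha\le\frac12$,
\item[(iv)] $\|\one_{P_N}\|_{M_p}\approx\La_p(\log N)$ for $N\ge3$.
\end{enumerate}
\end{thm}

The theorem rests on two results. The first gives a lower bound for every regularization of the disc multiplier.

\begin{thm}\label{thm:lower}
Let $2\le p\le4$ and $0<\delta\le\frac13$. If $m\in M_p$ and $m(\xi)=\one_\D(\xi)$ whenever $\big||\xi|-1\big|>\delta$, then
$\|m\|_{M_p}\gc\La_p(\log\frac1\delta)$.
\end{thm}

The second is a restricted $L^4$ inequality. It says that on bounded functions the sum over all annuli obeys the same estimate as a single annulus.

\begin{thm}\label{thm:upper}
Let $0<\delta\le\frac13$ and $m(\xi)=\om(1-|\xi|^2)$, where $\om\in C^5((-\infty,1])$ vanishes for $t\le-3$ and
\begin{equation}\label{eq:symbol}
|\om^{(j)}(t)|\le(\delta+|t|)^{-j},\qquad 0\le j\le5.
\end{equation}
Then for all $f\in L^2\cap L^\infty(\R^2)$
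\begin{equation}\label{eq:upper}
\|m(D)f\|_4^4\lc\log\tfrac1\delta\ \|f\|_\infty^2\,\|m(D)f\|_2^2 .
\end{equation}
\end{thm}

By duality, $m(D)$ is then of weak type $(\frac43,\frac43)$ with norm $O((\log\frac1\delta)^{1/4})$.

The proof of Theorem \ref{thm:lower} starts from the finite scale form of Fefferman's argument in \cite{BCRS}: on short arcs the multiplier acts as a family of one-dimensional operators, in a number of directions which is a power of $1/\delta$. We test these operators on a Besicovitch set whose reaches extend over many dyadic distances. This produces the second factor in $\La_p$. For Theorem \ref{thm:upper} we estimate similar one-dimensional operators with exactly the loss caused by Besicovitch sets. We then show that what they fail to control is a smaller copy of the original problem, and conclude by induction on $\log\frac1\delta$.

\subsubsection*{Notation}
The relation $a\lc b$ means that $a/b$ is bounded by a constant depending only on fixed cutoff functions, and $a\approx b$ means $a\lc b\lc a$. We use $\widehat f(\xi)=\int f(x)e^{-i\inn x\xi}\ud x$, and $m(D)$ is the operator with multiplier $m$. We often use that $\La_p(L)\le\La_p(CL)\le C\La_p(L)$ for $C\ge1$.

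\section{Proof of Theorem \ref{thm:lower}}

We begin with a variant of the construction in \cite{Ke}. Each line of that construction is replaced by a narrow pencil of $2^K$ lines, so that the reaches stay evenly spread up to distance $2^K$.

\begin{lemma}\label{lem:besi}
Let $1\le K\le n$ be integers. There are $2^{n+K}$ affine functions $\ell_\nu$, with slopes $a_\nu\in[0,1]$, such that the parallelograms
\begin{align*}
T_\nu&=\{x:0\le x_1\le1,\ |x_2-\ell_\nu(x_1)|\le2^{-n}\},\\
T_\nu^*&=\{x:2\le x_1\le2^{K+1},\ |x_2-\ell_\nu(x_1)|\le2^{-n}\}
\end{align*}
satisfy
\begin{equation}\label{eq:besi}
\meas\Big(\bigcup_\nu T_\nu\Big)\lc\frac1n,\qquad
\sum_\nu\one_{T_\nu^*}(x)\lc\frac{2^K}{x_1}\,\one_{\{2\le x_1\le 2^{K+1},\ |x_2|\le2x_1\}} .
\end{equation}
\end{lemma}

\begin{proof}
For $\nu=(\epsilon,j)$ with $\epsilon\in\{0,1\}^n$ and $0\le j<2^K$ put
\[
l_\epsilon(s)=\sum_{i=1}^n\epsilon_i2^{-i}\Big(s-\frac in\Big),\qquad
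\ell_\nu(s)=l_\epsilon(s)+j2^{-n-K}s .
\]
Let $1\le k\le n$ and $\frac{k-1}n\le s\le\frac kn$. The terms of $l_\epsilon(s)$ with $i>k$ add up to at most $3\cdot2^{-k}/n$ in absolute value. Hence the slice of $\bigcup T_\nu$ at $x_1=s$ is covered by $2^k$ intervals of length $6\cdot2^{-k}/n+4\cdot2^{-n}$. Integration in $s$ gives the first inequality.

Now let $2\le s\le 2^{K+1}$. If $\epsilon$ and $\epsilon'$ first differ in position $i$, then
\[
|l_\epsilon(s)-l_{\epsilon'}(s)|\ge\Big(s-\frac in\Big)\Big(2^{-i}-\sum_{i<k\le n}2^{-k}\Big)\ge2^{-n-1}s .
\]
If $(s,x_2)\in T_\nu^*$, then $|x_2|\le2s$ and $|x_2-l_\epsilon(s)|\le\frac32\,2^{-n}s$. This leaves at most seven choices of $\epsilon$, and for each of them at most $1+2^{K+1}/s$ choices of $j$.
\end{proof}

The next lemma follows the scheme of \cite{Fe71} and \cite[Lemma 2.3]{BCRS}.

\begin{lemma}\label{lem:test}
There is $c_0\in(0,1)$ with the following property. Let $2\le p\le4$ and let $1\le K\le n$ be integers with $K(4-p)\le2$. Let $m\in M_p$ and $R>0$, and suppose that for every unit vector $e$
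\begin{equation}\label{eq:flat}
\big|m(e+R^{-1}\xi)-\one_{\{\inn\xi e<0\}}\big|\le c_02^{-K}
\quad\text{if }|\xi|\le2^{4n},\ |\inn\xi e|\ge2^{-4n}.
\end{equation}
Then $\|m\|_{M_p}\gc n^{\frac12-\frac1p}K^{\frac34}$.
\end{lemma}

\begin{proof}
With the notation of Lemma \ref{lem:besi} let $E=\bigcup T_\nu$, $f_\nu=\one_{T_\nu^*}$ and $e_\nu=(1,a_\nu)/\sqrt{1+a_\nu^2}$. Let $H_\nu$ and $A_\nu$ be the operators with multipliers $\one_{\{\inn\xi{e_\nu}<0\}}$ and $m(e_\nu+R^{-1}\xi)$. On each line parallel to $e_\nu$ the operator $H_\nu$ is a Riesz projection. Thus for $x\in T_\nu$
\[
|H_\nu f_\nu(x)|=\frac1{2\pi}\int_2^{2^{K+1}}\frac{\ud s}{s-x_1}\gc K,
\]
and since $\sum_\nu\meas(T_\nu)=2^{K+1}$,
\begin{equation}\label{eq:t1}
\Big(\int_E\sum_\nu|H_\nu f_\nu|^2\Big)^{1/2}\gc K2^{K/2}.
\end{equation}

Each $A_\nu$ is obtained from the single operator $m(R^{-1}D)$ by conjugation with a modulation. By Khinchine's inequality and \eqref{eq:besi},
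\[
\Big\|\Big(\sum_\nu|A_\nu f_\nu|^2\Big)^{1/2}\Big\|_p
\lc\|m\|_{M_p}2^{K/2}\Big(\int_2^{2^{K+1}}s^{\frac{4-p}2}\,\frac{\ud s}s\Big)^{1/p}.
\]
The last integral is $O(K)$ because $K(4-p)\le2$. H\"older's inequality on $E$ now gives
\begin{equation}\label{eq:t2}
\Big(\int_E\sum_\nu|A_\nu f_\nu|^2\Big)^{1/2}\lc\|m\|_{M_p}\,n^{\frac1p-\frac12}K^{\frac1p}2^{K/2}.
\end{equation}

It remains to compare $A_\nu$ with $H_\nu$. In the coordinates $\zeta_1=\xi_1+a_\nu\xi_2$, $\zeta_2=\xi_2$ we have
\[
|\widehat{f_\nu}(\xi)|\lc\min\{2^K,|\zeta_1|^{-1}\}\min\{2^{-n},|\zeta_2|^{-1}\}.
\]
A point not covered by \eqref{eq:flat} satisfies $|\zeta_1|\le2^{1-4n}$ or $\max_i|\zeta_i|\ge2^{4n}/3$. Since $K\le n$, the integral of $|\widehat{f_\nu}|^2$ over these points is $O(2^{-3n})$. There are at most $4^n$ indices $\nu$, and $\sum_\nu\|f_\nu\|_2^2\lc4^K$. Also $\frac12\le\|m\|_\infty\le\|m\|_{M_p}$. By Plancherel's theorem,
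\begin{equation}\label{eq:t3}
\Big(\sum_\nu\|(A_\nu-H_\nu)f_\nu\|_2^2\Big)^{1/2}\lc c_0+2^{-n/2}\|m\|_{M_p}.
\end{equation}
For small $c_0$ the first term on the right is absorbed by \eqref{eq:t1}, and the second is dominated by the right side of \eqref{eq:t2}. Hence $\|m\|_{M_p}\gc n^{1/2-1/p}K^{1-1/p}$. Finally $K^{1/p-1/4}\lc1$, again because $K(4-p)\le2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}, conclusion]
As $\|m\|_{M_p}\ge1$, we may assume that $n=\lfloor\frac1{22}\log_2\frac1\delta\rfloor\ge1$. Let $R=2^{16n}$. For $\xi$ as in \eqref{eq:flat} the number
\[
|e+R^{-1}\xi|^2-1=2R^{-1}\inn\xi e+R^{-2}|\xi|^2
\]
has the sign of $\inn\xi e$, and its absolute value is at least $2^{-20n}>3\delta$. So the left side of \eqref{eq:flat} vanishes. Apply Lemma \ref{lem:test} with the largest $K\le n$ such that $K(4-p)\le2$.
\end{proof}

\section{Proof of Theorem \ref{thm:upper}}

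We first estimate families of one-dimensional singular integrals. Call $b$ a \emph{Mikhlin multiplier} if $b\in C^3(\R\setminus\{0\})$ and $|b^{(j)}(t)|\le|t|^{-j}$ for $0\le j\le3$. Away from the origin its kernel $\kappa$ satisfies $|\kappa(t)|+|t\kappa'(t)|\lc|t|^{-1}$.

The geometric input is the following theorem of Katz \cite{Ka}, proved earlier for equally spaced directions by Str\"omberg \cite{St}. For any $N\ge2$ vectors $v_\nu\in\R^2$ the maximal function
$\mathfrak Mw(x)=\sup_\nu\sup_{r>0}\frac1{2r}\int_{-r}^r|w(x+tv_\nu)|\ud t$ satisfies
\begin{equation}\label{eq:katz}
\meas\{\mathfrak Mw>\la\}\lc\la^{-2}\log N\,\|w\|_2^2 .
\end{equation}
The use of such maximal functions for this purpose goes back to \cite{Co77}. Estimates closely related to the next lemma are in \cite{ADHPR}; see also the exceptional set argument in \cite{BT}. For us it is essential that the $L^2$ norm on the right is that of the output.

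\begin{lemma}\label{lem:dir}
Let $v_\nu=(c_\nu,1)$, $\nu=1,\dots,N$, with $N\ge2$. For $k\in\Z$ let $b_{\nu,k}$ be Mikhlin multipliers, and let $f_{\nu,k}$ be a bounded family in $L^2(\R^2)$ such that $\sum_\nu|f_{\nu,k}|^2\le1$ for each $k$. Put
\[
g_\nu=\sum_{k\in\Z}\frac{b_{\nu,k}(\inn{v_\nu}D)f_{\nu,k}}{1+k^2},\qquad
G=\Big(\sum_\nu|g_\nu|^2\Big)^{1/2}.
\]
Then $\|G\|_4^4\lc\log N\,\|G\|_2^2$.
\end{lemma}

\begin{proof}
We first work on the real line. Let $w\ge0$ be bounded and compactly supported, and let $M$ be the uncentered Hardy--Littlewood maximal operator. For $\la>0$ consider the maximal dyadic intervals $J$ on which the mean of $w$ exceeds $\la$, and let $\Omega$ be their union. Let $\E_\la$ be the orthogonal projection which replaces a function by its mean on each $J$ and leaves it unchanged off $\Omega$. The mean of $w$ on each $J$ is at most $2\la$, and $w\le\la$ a.e.\ off $\Omega$. Therefore
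\begin{equation}\label{eq:d1}
\int|\E_\la g|^2w\le2\la\|g\|_2^2 .
\end{equation}
We claim that for every Mikhlin multiplier $b$
\begin{equation}\label{eq:d2}
\|(I-\E_\la)b(D)f\|_2\lc\sum_{s\ge0}2^{-3s/2}\big\|f\one_{\{Mw>2^{-s-2}\la\}}\big\|_2 .
\end{equation}

We may assume $w\neq0$, so that $Mw>0$ everywhere. Write $f=\sum_{s\ge0}f^s$, where $f^0$ is the restriction of $f$ to $\{Mw>\la/4\}$ and, for $s\ge1$, $f^s$ is its restriction to $\{2^{-s-2}\la<Mw\le2^{-s-1}\la\}$. For $f^0$ we use the $L^2$ boundedness of $b(D)$.

Let $s\ge1$. Since $Mw(y)\ge\la|J|/(|J|+\dist(y,J))$, the function $f^s$ vanishes within distance $2^s|J|$ of each $J$. The bound for $\kappa'$ then gives, for $x,x'\in J$,
\[
|b(D)f^s(x)-b(D)f^s(x')|\lc|J|\int_{|x-y|\ge2^s|J|}\frac{|f^s(y)|}{|x-y|^2}\ud y\lc2^{-s}Mf^s(x).
\]
Thus $|(I-\E_\la)b(D)f^s|\lc2^{-s}\one_\Omega Mf^s$.

Next, $M\one_\Omega\le3\la^{-1}Mw$. To see this let $I'$ be an interval containing $x$. If $I'$ meets some $J$ with $|J|\ge|I'|$, then $Mw(x)\ge\la/3$. Otherwise every $J$ meeting $I'$ lies in $3I'$, and $\meas(I'\cap\Omega)\le\la^{-1}\int_{3I'}w$. By the Fefferman--Stein inequality $\int(Mg)^2W\lc\int|g|^2MW$, valid for all $W\ge0$ (\cite{FS}), we obtain
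\[
\int_\Omega(Mf^s)^2\lc\la^{-1}\int|f^s|^2Mw\lc2^{-s}\|f^s\|_2^2 .
\]
This proves \eqref{eq:d2}.

Now let $w\ge0$ be bounded and compactly supported in $\R^2$, with $\|w\|_2=1$. Carry out the above construction on each line $t\mapsto(y,0)+tv_\nu$, and call the resulting projection $\E_\la^\nu$. On these lines $Mw\le2\mathfrak Mw$. By \eqref{eq:d2}, Minkowski's inequality, the hypothesis on $f_{\nu,k}$, and \eqref{eq:katz},
\begin{equation}\label{eq:d3}
\begin{split}
\Big(\sum_\nu\|g_\nu-\E^\nu_\la g_\nu\|_2^2\Big)^{1/2}
&\lc\sum_{s\ge0}2^{-3s/2}\meas\{\mathfrak Mw>2^{-s-3}\la\}^{1/2}\\
&\lc\la^{-1}(\log N)^{1/2}.
\end{split}
\end{equation}
Let $\la_i=2^i\la_0$. We have $\E^\nu_{2\la}\E^\nu_\la=\E^\nu_\la$, and $\E^\nu_\la=I$ for large $\la$. Hence
\[
g_\nu=\E^\nu_{\la_0}g_\nu+\sum_{i\ge0}\E^\nu_{\la_{i+1}}\big(g_\nu-\E^\nu_{\la_i}g_\nu\big).
\]
From \eqref{eq:d1} and \eqref{eq:d3} we get
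\[
\Big(\int G^2w\Big)^{1/2}\lc\la_0^{1/2}\|G\|_2+\sum_{i\ge0}\la_i^{-1/2}(\log N)^{1/2}.
\]
The choice $\la_0=(\log N)^{1/2}/\|G\|_2$ gives $\int G^2w\lc(\log N)^{1/2}\|G\|_2$. Take the supremum over $w$.
\end{proof}

We next introduce a class of multipliers which is invariant under parabolic rescaling. Let $\Gamma$ be the set of $\ga\in C^2(\R)$ with $\ga(0)=\ga'(0)=0$ and $1\le\ga''\le2$. Let $\cA(\delta)$ be the set of $a\in C^5(\R^2)$, supported in $[-1,1]^2$, such that
\[
|\partial_s^i\partial_\sigma^ja(s,\sigma)|\le(\delta+|\sigma|)^{-j},\qquad i+j\le5 .
\]
We write $m_{a,\ga}(\xi)=a(\xi_1,\xi_2-\ga(\xi_1))$. Fix smooth functions $\chi,\varphi:\R\to[0,1]$ supported in $[-1,1]$, with $\sum_{\nu\in\Z}\chi(\cdot-\nu)=1$ and $\varphi=1$ on $[-\frac12,\frac12]$.

\begin{lemma}\label{lem:lin}
Let $0<r\le\frac12$, $\ga\in\Gamma$ and $a\in\cA(r^2)$.

{\rm(i)} Let $s_0\in\R$, and let $\ga_0$ be an affine function whose graph is a tangent or a secant of the graph of $\ga$ over $[s_0-r,s_0+r]$. Then there are Mikhlin multipliers $b_k$ and an absolute constant $C$ such that for $|\xi_1-s_0|\le r$
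\[
m_{a,\ga}(\xi)=C\sum_{k\in\Z}\frac{b_k(\xi_2-\ga_0(\xi_1))}{1+k^2}\,e^{ik(\xi_1-s_0)/r}.
\]

{\rm(ii)} Let $f\in L^2\cap L^\infty$, $u=m_{a,\ga}(D)f$ and $u_\nu=\chi(r^{-1}D_1-\nu)u$. Then
\[
\Big\|\sum_\nu|u_\nu|^2\Big\|_2^2\lc\log\tfrac1r\ \|f\|_\infty^2\|u\|_2^2 .
\]
\end{lemma}

\begin{proof}
The function $q(y)=(\ga-\ga_0)(s_0+ry)$ and its first two derivatives are $O(r^2)$ for $|y|\le2$. In particular $r^2+|t-q(y)|\approx r^2+|t|$. It follows that
\[
b(y,t)=\varphi(y/2)\,a(s_0+ry,t-q(y))
\]
satisfies $|\partial_y^i\partial_t^jb|\lc|t|^{-j}$ for $i\le2$, $j\le3$. Expanding $b(\cdot,t)$ in a Fourier series on $[-\pi,\pi]$ gives (i).

For (ii) let $f_\nu=\varphi(\frac12(r^{-1}D_1-\nu))f$. With a fixed Schwartz function $\kappa$,
\[
f_\nu(x)=\int\kappa(t)f(x_1-t/r,x_2)e^{i\nu t}\ud t .
\]
Periodizing in $t$ and applying Bessel's inequality we get the well-known bound $\sum_\nu|f_\nu|^2\lc\|f\|_\infty^2$, due to Carleson (cf.\ \cite{Co79,CS}).

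We have $u_\nu=m_\nu(D)f_\nu$ with $m_\nu(\xi)=\chi(r^{-1}\xi_1-\nu)m_{a,\ga}(\xi)$. Repeat the proof of (i) with $s_0=\nu r$, with $\ga_0$ the tangent at $s_0$, and with $\chi(y)$ in place of $\varphi(y/2)$. This gives an expansion of $m_\nu$ which is valid for $|\xi_1-\nu r|\le\pi r$, and hence on the support of $\widehat{f_\nu}$. Write $\xi_2-\ga_0(\xi_1)=\inn{v_\nu}\xi-d_\nu$, where $v_\nu=(-\ga'(\nu r),1)$. Then
\begin{gather*}
e^{-id_\nu x_2}u_\nu=C\sum_k\frac{b_{\nu,k}(\inn{v_\nu}D)f_{\nu,k}}{1+k^2},\\
f_{\nu,k}(x)=e^{-i(d_\nu x_2+k\nu)}f_\nu(x_1+k/r,x_2).
\end{gather*}
The translation does not depend on $\nu$, so $\sum_\nu|f_{\nu,k}|^2\lc\|f\|_\infty^2$. Only $O(1/r)$ of the $u_\nu$ are nonzero, and Lemma \ref{lem:dir} applies.
\end{proof}

The next lemma isolates the frequencies of $|u|^2$ which are not controlled by the square function. It combines Fefferman's biorthogonality argument \cite{Fe73} with a splitting in the spirit of the high--low method \cite{GMW}.

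Let $0<r\le\rho$, $\ga\in\Gamma$ and $\cN=\{\xi:|\xi_2-\ga(\xi_1)|\le r\rho\}$. A finite sum $u=\sum u_\nu$ of $L^2$ functions is a \emph{decomposition at scale $t$} if $\widehat{u_\nu}$ is supported in $\cN_\nu=\cN\cap(I_\nu\times\R)$, where the $I_\nu$ are closed intervals with $t\le|I_\nu|\le2t$ and no point lies in more than three of them.

\begin{lemma}\label{lem:three}
Let $\cP$ be the Fourier projection to $\{\eta:r<|\eta_1|\le\rho\}$. For every decomposition of $u$ at scale $r$,
\begin{equation}\label{eq:outer}
\big\|(I-\cP)|u|^2\big\|_2\lc\Big\|\sum_\nu|u_\nu|^2\Big\|_2 .
\end{equation}
For every decomposition of $u$ at scale $\rho$,
\begin{equation}\label{eq:middle}
\big\|\cP|u|^2\big\|_2^2\lc\sum_\nu\|u_\nu\|_4^4 .
\end{equation}
\end{lemma}

\begin{proof}
The Fourier transform of $u_\nu\overline{u_{\nu'}}$ is supported in $\cN_\nu-\cN_{\nu'}$. Suppose that $\eta=\xi-\xi'=\zeta-\zeta'$ with $\xi,\xi',\zeta,\zeta'\in\cN$. Then
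\[
\Big|\int_0^{\eta_1}\big(\ga'(\xi_1'+t)-\ga'(\zeta_1'+t)\big)\ud t\Big|
=|\ga(\xi_1)-\ga(\xi_1')-\ga(\zeta_1)+\ga(\zeta_1')|\le4r\rho .
\]
Since $\ga''\ge1$, we get
\begin{equation}\label{eq:geom}
|\xi_1-\zeta_1|=|\xi_1'-\zeta_1'|\le4r\rho/|\eta_1| .
\end{equation}

Consider a decomposition at scale $r$. By \eqref{eq:geom} each $\eta$ with $|\eta_1|>\rho$ lies in $O(1)$ of the sets $\cN_\nu-\cN_{\nu'}$. So the part of $|u|^2$ with these frequencies has squared $L^2$ norm at most a constant times
\[
\sum_{\nu,\nu'}\|u_\nu\overline{u_{\nu'}}\|_2^2=\Big\|\sum_\nu|u_\nu|^2\Big\|_2^2 .
\]
Only pairs with $\dist(I_\nu,I_{\nu'})\le r$ contribute to the frequencies $|\eta_1|\le r$. The sum of $|u_\nu u_{\nu'}|$ over these pairs is $\lc\sum|u_\nu|^2$. This proves \eqref{eq:outer}.

Now consider a decomposition at scale $\rho$. Only pairs with $\dist(I_\nu,I_{\nu'})\le\rho$ contribute to $\cP|u|^2$. By \eqref{eq:geom} each $\eta$ with $|\eta_1|>r$ lies in $O(1)$ of the sets $\cN_\nu-\cN_{\nu'}$. Hence \eqref{eq:middle} follows from Plancherel's theorem and $\|u_\nu\overline{u_{\nu'}}\|_2^2\le\|u_\nu\|_4^4+\|u_{\nu'}\|_4^4$.
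\end{proof}

For an integer $n\ge1$ let $Q(n)$ be the best constant in
\[
\|m_{a,\ga}(D)f\|_4^4\le Q(n)\,\|f\|_\infty^2\,\|m_{a,\ga}(D)f\|_2^2
\]
for all $\ga\in\Gamma$, $a\in\cA(4^{-n})$ and $f\in L^2\cap L^\infty$. Clearly $Q$ is nondecreasing. It is finite because $m_{a,\ga}$ is supported in a fixed ball and has $C^2$ norm $O(4^{2n})$, so that its kernel has $L^1$ norm $O(4^{2n})$. The best constant for a given multiplier does not change under an invertible affine change of the frequency variable.

\begin{lemma}\label{lem:rec}
There is an absolute constant $C_1$ such that for all integers $B\ge2$ and $\ell\ge1$
\[
Q(B\ell)\le C_1\big(Q(2\ell)+B^9\ell\big).
\]
\end{lemma}

\begin{proof}
Let $n=B\ell$, $a\in\cA(4^{-n})$, $\|f\|_\infty=1$ and $u=m_{a,\ga}(D)f$. We abbreviate $Q=Q(2\ell)$. Set
\[
\phi_0(\sigma)=1-\varphi(4^\ell\sigma),\qquad \phi_{B-1}(\sigma)=\varphi(4^{(B-1)\ell}\sigma),
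\]
and $\phi_j(\sigma)=\varphi(4^{j\ell}\sigma)-\varphi(4^{(j+1)\ell}\sigma)$ for $0<j<B-1$. These functions are nonnegative and have sum one. Let $a_j=a\phi_j$ and $u^j=m_{a_j,\ga}(D)f$. Then
\[
u=\sum_{j=0}^{B-1}u^j,\qquad\sum_j\|u^j\|_2^2\le\|u\|_2^2 .
\]
With $r_j=2^{-(j+1)\ell}$ we have $a_j\in C\cA(r_j^2)$, where $C$ is absolute. In particular $\|u^0\|_4^4\lc Q\|u\|_2^2$.

Let $j\ge1$ and $\rho_j=2^{-(j-1)\ell}$. Then $a_j$ is supported where $|\sigma|\le4^{-j\ell}=r_j\rho_j$. Write
\[
|u^j|^2=X_j+Y_j,
\]
where $Y_j$ is the Fourier projection of $|u^j|^2$ to $\{r_j<|\eta_1|\le\rho_j\}$. By \eqref{eq:outer} and Lemma \ref{lem:lin}(ii),
\begin{equation}\label{eq:X}
\|X_j\|_2^2\lc n\|u^j\|_2^2 .
\end{equation}

To estimate $Y_j$ we use parabolic rescaling, as in \cite{TVV}. Write $\rho=\rho_j$ and $u^j_\nu=\chi(\rho^{-1}D_1-\nu)u^j$, and let $s=\nu\rho$. The substitution
\[
\xi=\big(s+\rho\zeta_1,\ \ga(s)+\rho\ga'(s)\zeta_1+\rho^2\zeta_2\big)
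\]
turns the multiplier of $f\mapsto u^j_\nu$ into $m_{\tilde a,\tilde\ga}(\zeta)$, where
\begin{align*}
\tilde\ga(y)&=\rho^{-2}\big(\ga(s+\rho y)-\ga(s)-\rho\ga'(s)y\big),\\
\tilde a(y,\sigma)&=\chi(y)\,a_j(s+\rho y,\rho^2\sigma).
\end{align*}
Here $\tilde\ga\in\Gamma$. Moreover $\tilde a\in C\cA(4^{-2\ell})$, because $\rho\le1$ and $r_j/\rho=4^{-\ell}$. Thus $\|u^j_\nu\|_4^4\lc Q\|u^j_\nu\|_2^2$, and \eqref{eq:middle} gives
\begin{equation}\label{eq:Y}
\|Y_j\|_2^2\lc Q\|u^j\|_2^2 .
\end{equation}

The main point is that $\rho_{j+2}=r_j$, so the $Y_j$ with $j$ of a fixed parity are mutually orthogonal. Restrict all sums to the $j\ge1$ of one parity. By \eqref{eq:X} and \eqref{eq:Y},
\[
\Big\|\sum_j|u^j|^2\Big\|_2^2\lc(Q+B^2n)\|u\|_2^2 .
\]
The same orthogonality controls the cross terms: for $j\ne j'$,
\[
\big\|u^j\overline{u^{j'}}\big\|_2^2=\inn{X_j+Y_j}{X_{j'}+Y_{j'}}\lc\big(n+\sqrt{nQ}\,\big)\|u\|_2^2 .
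\]
Consequently
\[
\Big\|\sum_ju^j\Big\|_4^4\lc\big(Q+B^4n+B^4\sqrt{nQ}\,\big)\|u\|_2^2\lc(Q+B^8n)\|u\|_2^2 .
\]
Adding the two parity classes and $u^0$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}, conclusion]
Fix an integer $d\ge\max\{2,2C_1\}$ and put $q_i=d^{-i}Q(2d^i)$. Lemma \ref{lem:rec} with $B=2d$ and $\ell=d^i$ gives $q_{i+1}\le\frac12q_i+C$. So the $q_i$ are bounded, and by monotonicity
\begin{equation}\label{eq:Q}
Q(n)\lc n .
\end{equation}

Split $m$ by a fixed finite partition of unity, consisting of smooth nonnegative functions. The piece supported away from the circle has a kernel with $L^1$ norm $O(1)$, and satisfies \eqref{eq:upper} trivially. After a rotation each other piece is supported where $|\xi_1|\le\frac14$ and $|\xi_2+1|\le\frac14$.

Choose $\ga\in\Gamma$ with $\ga(s)=1-\sqrt{1-s^2}$ for $|s|\le\frac12$. For $|s|,|\sigma|\le\frac12$,
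\begin{equation}\label{eq:chart}
1-|\xi|^2=\sigma\big(2\sqrt{1-s^2}-\sigma\big)\qquad\text{if }\xi=(s,\ga(s)-1+\sigma),
\end{equation}
and the last factor is smooth with values in $[1,3]$. By \eqref{eq:symbol} the piece is therefore a translate of $m_{a,\ga}$ with $a\in C\cA(\delta)$, and \eqref{eq:Q} gives \eqref{eq:upper} for it. Each piece is dominated in absolute value by $|m|$, so summing proves \eqref{eq:upper} for $m$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We need the Marcinkiewicz interpolation argument with a precise constant.

\begin{lemma}\label{lem:interp}
Let $L\ge1$. Suppose that $\|m\|_\infty\le1$, $\|m\|_{M_8}\le e^L$, and $\|m(D)f\|_4^4\le L\meas(F)$ whenever $|f|\le\one_F$. Then $\|m\|_{M_p}\lc\La_p(L)$ for $2\le p\le4$.
\end{lemma}

\begin{proof}
First let $3\le p<4$ and $\eps=4-p$. The function $\Phi(y)=\min\{y^2,y^4\}$ satisfies, for $y,z\ge0$,
\[
y^p\le\eps\int_0^\infty\Phi(y/\la)\la^{p-1}\ud\la,\qquad\Phi(y+z)\le16(y^2+z^4).
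\]
Let $F_i=\{2^{i-1}<|f|\le2^i\}$ and $\beta_i=(2^{ip}\meas(F_i))^{1/4}$. For $2^k\le\la L^{-1/2}<2^{k+1}$ we use the $L^2$ bound on the sets $F_i$ with $i>k$ and the $L^4$ bound on the others. This gives
\[
\int\Phi\Big(\frac{|m(D)f|}\la\Big)\ud x\lc\frac1{\la^2}\sum_{i>k}4^i\meas(F_i)+\frac L{\la^4}\Big(\sum_{i\le k}2^i\meas(F_i)^{1/4}\Big)^4 .
\]
Integrating in $\la$ and applying Young's inequality on $\Z$ we obtain
\begin{align*}
\|m(D)f\|_p^p&\lc\eps L^{\frac p2-1}\sum_k\Big[\sum_{i>k}2^{(k-i)(p-2)}\beta_i^4+\Big(\sum_{i\le k}2^{(i-k)\eps/4}\beta_i\Big)^4\Big]\\
&\lc\eps^{-3}L^{\frac p2-1}\|f\|_p^p .
\end{align*}
Since $\eps^{-3/p}\lc\eps^{-3/4}$, this proves the lemma for $3\le p\le p_0:=4-1/L$.

The range $2\le p\le3$ follows from the Riesz--Thorin theorem. For $p_0\le p\le4$ we have $\La_p(L)\approx L$, and $\frac1p=\frac{1-\theta}{p_0}+\frac\theta8$ with $0\le\theta\le1/L$. Another application of that theorem finishes the proof.
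\end{proof}

A multiplier as in Theorem \ref{thm:upper} has a kernel with $L^1$ norm $O(\delta^{-2})$. Hence Lemma \ref{lem:interp} shows that for all such multipliers
\begin{equation}\label{eq:Mp}
\|m\|_{M_p}\lc\La_p(\log\tfrac1\delta),\qquad2\le p\le4 .
\end{equation}
For polygons we need one more estimate.

\begin{lemma}\label{lem:poly}
If $|f|\le\one_F$, then $\|\one_{P_N}(D)f\|_4^4\lc\log N\,\meas(F)$.
\end{lemma}

\begin{proof}
We may assume that $N$ is large. Let $\psi(\xi)=\varphi(N^2(1-|\xi|^2)/20)$. The inradius of $P_N$ is $\cos(\pi/N)$, so
\[
\one_{P_N}=(1-\psi)\one_\D+\psi\one_{P_N}.
\]
Theorem \ref{thm:upper} with $\delta=N^{-2}$ handles the first term.

We localize, rotate and translate the second term as in the proof of that theorem. Let $r=5/N$. By \eqref{eq:chart} we are left with a multiplier
\[
m_{a,\ga}(\xi)\sum_\nu\one_{I_\nu}(\xi_1)\,\one_{(0,\infty)}(\xi_2-\ga_\nu(\xi_1)).
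\]
Here $a\in C\cA(r^2)$ is supported where $|s|\le\frac14$ and $|\sigma|\le r^2$. The relevant sides of the polygon are the graphs of secants $\ga_\nu$ over consecutive intervals $I_\nu$, and $r\le|I_\nu|\le2r$.

Let $u=\sum u_\nu$ be the corresponding image of $f$. By \eqref{eq:outer} with $\rho=r$, in which case $\cP=0$,
\[
\|u\|_4\lc\Big\|\Big(\sum_\nu|u_\nu|^2\Big)^{1/2}\Big\|_4 .
\]
Lemma \ref{lem:dir}, applied on each dyadic level set of $(\sum|f_\nu|^2)^{1/2}$, shows that for Mikhlin multipliers $b_\nu$ and at most $N$ directions
\begin{equation}\label{eq:lorentz}
\Big\|\Big(\sum_\nu|b_\nu(\inn{v_\nu}D)f_\nu|^2\Big)^{1/2}\Big\|_4
\lc(\log N)^{1/4}\Big\|\Big(\sum_\nu|f_\nu|^2\Big)^{1/2}\Big\|_{L^{4,1}} .
\end{equation}
Expand $m_{a,\ga}$ over $I_\nu$ by Lemma \ref{lem:lin}(i), with $\ga_0=\ga_\nu$. The functions $b_k\one_{(0,\infty)}$ are again Mikhlin multipliers. As in the proof of Lemma \ref{lem:lin}(ii), for each $k$ the remaining factors amount to modulations and a translation independent of $\nu$. So \eqref{eq:lorentz} gives
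\[
\|u\|_4\lc(\log N)^{1/4}\Big\|\Big(\sum_\nu|\one_{I_\nu}(D_1)f|^2\Big)^{1/2}\Big\|_{L^{4,1}} .
\]
The square function of an arbitrary family of disjoint intervals is bounded on $L^q$ for $2\le q<\infty$, uniformly in the family (\cite{RdF}). By interpolation it is bounded on $L^{4,1}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, conclusion]
Part (ii) follows from \eqref{eq:Mp} and Theorem \ref{thm:lower}. In the other parts we may assume for the lower bounds that $N$ and $R$ are large, since all the norms are at least one.

For (iv), cutting $P_N$ into $N$ triangles shows that $\|\one_{P_N}\|_{M_8}\lc N$. The upper bound then follows from Lemmas \ref{lem:interp} and \ref{lem:poly}. The lower bound is Theorem \ref{thm:lower} with $\delta=5N^{-2}$.

For (iii) let $L=1/\alpha$, $\psi_0(t)=1-\varphi(e^Lt)$, and $\psi_k(t)=\varphi(e^{kL}t)-\varphi(e^{(k+1)L}t)$ for $k\ge1$. Up to an absolute constant, $e^kt_+^\alpha\psi_k(t)$ satisfies \eqref{eq:symbol} with $\delta=e^{-(k+1)L}$. Thus
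\[
\|m_\alpha\|_{M_p}\lc\sum_{k\ge0}e^{-k}\La_p((k+1)L)\lc\La_p(L).
\]
For the converse let $\delta=e^{-L}$ and
\[
m(\xi)=\delta^{-1}\big[(1-|\xi|^2)_+-(1-\delta-|\xi|^2)_+\big].
\]
The beta integral gives
\[
m(\xi)=\frac{\sin\pi\alpha}{\pi\alpha\,\delta}\int_0^1t^\alpha m_\alpha(\xi/\sqrt t)\,\big[(1-t)^{-\alpha}-(1-\delta-t)_+^{-\alpha}\big]\ud t .
\]
The function in brackets has $L^1$ norm at most $2\delta^{1-\alpha}/(1-\alpha)\le4e\delta$. By dilation invariance $\|m\|_{M_p}\lc\|m_\alpha\|_{M_p}$, and Theorem \ref{thm:lower} applies to $m$.

For (i) let $A=\lfloor R^2\rfloor+1$ and $\om(t)=\one_{(0,\infty)}(t)(1-\varphi(At))$. Since $|k|^2$ is an integer, the multiplier of $S_R$ is the restriction to $\Z^2$ of the continuous function $\om(1-|\xi|^2/A)$. Such a restriction does not increase the multiplier norm (\cite{dL}). The upper bound now follows from \eqref{eq:Mp} with $\delta=1/A$.

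For the lower bound we use an extension argument of the kind found in \cite{Jo}. Let $\Theta$ be a Schwartz function such that $\widehat\Theta$ is supported in $[-1,1]^2$ and $\sum_{k\in\Z^2}|\widehat\Theta(k-\xi)|^2=1$. Put
\[
m(\xi)=\sum_{|k|\le R}|\widehat\Theta(k-\xi)|^2 .
\]
For a Schwartz function $f$ let $f_y$ be the $2\pi$-periodization of $f\,\Theta(\cdot-y)$. H\"older's inequality gives $\int\|f_y\|_{L^q(\T^2)}^q\ud y\le C^q\|f\|_q^q$ for $1\le q<\infty$. The $k$th Fourier coefficient of $f_y$ is
\[
(2\pi)^{-4}\int\widehat f(\xi)\widehat\Theta(k-\xi)e^{-i\inn{k-\xi}y}\ud\xi .
\]
By Plancherel's theorem in $y$ we get $\int\inn{S_Rf_y}{g_y}\ud y=c\inn{m(D)f}g$, with an absolute constant $c>0$. Hence $\|m\|_{M_p}\lc\|S_R\|_{L^p\to L^p}$. Finally, $m(R\,\cdot)$ satisfies the hypothesis of Theorem \ref{thm:lower} with $\delta=2/R$.
\end{proof}

\begin{remark}
The proof also gives the critical exponent for the logarithmic Bochner--Riesz multipliers
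\[
g_\beta(\xi)=\Big(\log\frac e{1-|\xi|^2}\Big)^{-\beta}\one_{\{|\xi|<1\}},\qquad\beta\ge0 .
\]
For $2<p<4$ we have $g_\beta\in M_p$ if $\beta>\frac12-\frac1p$, and $g_\beta\notin M_p$ if $\beta<\frac12-\frac1p$. The sufficient condition in \cite{CS} is $\beta>4(\frac12-\frac1p)$.

For the first assertion, cut $g_\beta$ smoothly into the pieces where the logarithm is comparable to $2^k$. By \eqref{eq:Mp} they have norms $O(2^{-k\beta}\La_p(2^k))$, and these are summable. For the second, let $R=2^{Mn}$ with $M$ large and fixed. For $\xi$ as in \eqref{eq:flat} with $\inn\xi e<0$, the logarithm at the point $e+R^{-1}\xi$ equals $\log R+O(n)$. So $(\log R)^\beta g_\beta$ satisfies \eqref{eq:flat} with $K=1$, and Lemma \ref{lem:test} gives $(Mn)^\beta\|g_\beta\|_{M_p}\gc n^{1/2-1/p}$ for all $n$. We do not decide the case $\beta=\frac12-\frac1p$.
\end{remark}

\end{document}
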